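\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,epigraph}
\usepackage[colorlinks=true]{hyperref}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\HH{\mathcal{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Abundance of real rational curves]
{Abundance of real rational curves on a fixed real K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real projective $K3$ surface of Picard number one with
a real point contains exponentially many real rational curves. Up to a
subexponential factor, the number of those of degree at most $d$ is at
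least the square root of the number of complex ones, and they can be
required to have a real branch in any given component of the real locus.
No genericity is assumed, and the result covers the surfaces whose
Welschinger-type count vanishes. It extends to higher Picard numbers when
the area class of the real structure is irrational.
\end{abstract}

\maketitle

\epigraph{\scriptsize\itshape ``\dots entre deux v\'erit\'es du domaine
r\'eel, le chemin le plus facile et le plus court passe bien souvent par
le domaine complexe.''}{\scriptsize Paul Painlev\'e}

\section*{Introduction}

Lower bounds in real enumerative geometry usually come from invariant
signed counts. In this way Welschinger's invariants \cite{w} revealed that
real rational curves on the plane are abundant \cite{iks}. In other
problems, such as the count of lines on hypersurfaces \cite{fk}, the signed
count has the size of the square root of the complex one. For $K3$
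surfaces, Kharlamov and R\u asdeaconu \cite{kr1} computed the signed count
$w_g$ of real rational curves in a primitive linear system of genus $g$. In
\cite{kr2} they compared it with the Yau--Zaslow number $c_g$ and found that
$|w_g|\ge c_g^{1/2-o(1)}$ whenever $w_g\ne0$.

That result concerns one linear system on each surface, and the surface
changes with $g$. Moreover, $w_g=0$ if $g$ is odd and the real locus has
Euler characteristic zero. In \cite{kr2} there are surfaces with real points
whose primitive system contains no real rational curve at all. So the basic
questions remain: {\it does a given real $K3$ surface with real points
contain real rational curves, and how many, compared with the complex ones?}

Over $\CC$, every projective $K3$ surface contains a rational curve, by a
theorem of Bogomolov and Mumford \cite{mm}. After the work of Bogomolov,
Hassett and Tschinkel \cite{bht} and of Li and Liedtke \cite{ll}, Chen,
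Gounelas and Liedtke \cite{cgl} proved that there are infinitely many. Their
proofs use degenerations and reduction modulo primes, and do not produce
real curves. The existence results on real rationally connected varieties,
for which we refer to \cite{wu}, do not apply either, since rational curves
on a $K3$ surface do not move.

Here we prove existence, together with the square root lower bound, for
every real projective $K3$ surface of Picard number one with a real point.
We count actual irreducible curves and use no signed invariant. The
mechanism is that almost any sequence of complex rational curves can be
joined into one half of a real rational curve, the other half being its
conjugate. This doubles the degree, whence the exponent $1/2$.

Several ingredients have known origins. Smoothing rigid trees of rational
curves is the method of \cite{mm,bht,ll}. The use of Ratner's theory to
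carry an open property from one $K3$ surface to others is due to Verbitsky,
see \cite{klv,v} and, for a recent instance, \cite{xz}. The description of a
node by Hardy spaces follows \cite{rrs}.

The results are stated in Section \ref{s:count}. In Section \ref{s:glue} we
show how to smooth a chain of rational curves of any length, provided that
it is closed off by holomorphic discs with very small periods, which we
call caps. The caps are constructed in Section \ref{s:caps}. Section
\ref{s:proof} contains the proofs of the theorems, and the last section
lists what is left open.

\section{Counting curves on a fixed surface}\label{s:count}

Let $X$ be a complex projective $K3$ surface of Picard number $\rho$, with an
ample class $H$ and a holomorphic $2$-form $\Omega\neq0$. A {\it rational
curve} is a reduced irreducible curve of geometric genus $0$. Let $N(d)$ be
the number of rational curves $C\subset X$ of degree $H\cdot C\le d$. It is
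finite, because $X$ is not uniruled.

If $X$ carries a real structure $c$, we choose $H$ and $\Omega$ so that
$c^*H=-H$ and $c^*\Omega=\overline\Omega$. Then $\re\Omega$ is an area form
on $X_\RR$. We still write $\rho$ for the Picard number over $\CC$. Let
$R(d)$ be the number of real, that is $c$-invariant, rational curves of
degree at most $d$. For a connected component $\Sigma$ of $X_\RR$, let
$R_\Sigma(d)$ count those with infinitely many points in $\Sigma$. These
are the images of the nonconstant real morphisms $\PP^1\to X$ that send
$\PP^1(\RR)$ to $\Sigma$.

\begin{thm}\label{main}
Let $X$ be a real projective $K3$ surface and $\Sigma$ a connected component
of $X_\RR$. Assume that $\rho=1$, or that the class of $\re\Omega$ is not
proportional to a rational class. Then the limit
$h=\lim_{d\to\infty}\frac1d\log N(d)$ exists, $0<h<\infty$, and
$$
\liminf_{d\to\infty}\frac{\log R_\Sigma(d)}{d}\ \ge\ \frac h2 .
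$$
In particular, $N(d)^{1/2-o(1)}\le R_\Sigma(d)\le N(d)$.
\end{thm}

For the generic surfaces of \cite{kr1,kr2} we can also treat an empty real
locus and give an explicit bound. Recall that
$\sum c_gq^g=\prod_{s\ge1}(1-q^s)^{-24}$, so that $\log c_g\sim4\pi\sqrt g$.

\begin{thm}\label{generic}
Let $X$ be a real $K3$ surface with $\Pic X=\ZZ L$, where $|L|$ is a real
linear system of genus $g\ge2$. Assume that all rational curves in $|L|$
are nodal, which holds generically \cite{chen}. Normalize the degree so
that the curves in $|mL|$ have degree $m$.
\begin{itemize}
\item[i)] If $X_\RR=\emptyset$ and $g$ is odd, then $X$ contains no real
rational curve.
\item[ii)] In all other cases, $h=\lim\frac1m\log N(m)$ exists, is finite, and
$$
\liminf_{m\to\infty}\frac{\log R(m)}m\ \ge\ \frac h2\ \ge\
\frac12\log(c_g-6g-20).
$$
\end{itemize}
\end{thm}

We identify $H_2(X,\ZZ)$ with $\Lambda=H^2(X,\ZZ)$ and write $\Omega(\gamma)$
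for the period of a class $\gamma$. The Torelli theorems, the surjectivity
of the period map and the description of the K\"ahler cone are used as in
\cite{huy}, and their real versions as in \cite{dik}.

\section{Gluing}\label{s:glue}

\subsection{Necks}
Let $\HH$ be the Sobolev space $W^{1,2}$ of maps from the circle $|z|=1$ to
$\CC^2$. Write $\HH=\HH_+\oplus\HH_-$, where $\HH_+$ is spanned by the powers
$z^j$ with $j\ge0$, and $\HH_-$ by those with $j<0$. The two components of
a loop are its {\it regular} and {\it principal} parts. A {\it chart} on a
$K3$ surface is an open set identified with a ball in $\CC^2$. The
{\it flow} of a loop $\ell\in\HH$ lying in a chart is
$\varphi(\ell)=\oint\ell^*\theta$, where $\theta$ is a holomorphic primitive
of $\Omega$. It is holomorphic in $\ell$ and vanishes on $\HH_+$. For
$a\in\HH_+$ and $v\in\CC^2$,
\begin{equation}\label{residue}
\frac{d}{d\lambda}\Big|_{\lambda=0}\varphi(a+\lambda v/z)
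=2\pi i\,\Omega\big(v,\dot a(0)\big).
\end{equation}

Let $a,a'\in\HH_+$ lie in one chart, and let $\zeta,\zeta',q$ be small
complex numbers with $a(\zeta)=a'(\zeta')$. The associated {\it neck} is the
map $a(z)+a'(w)-a(\zeta)$ defined on the curve
$$
(z-\zeta)(w-\zeta')=q,\qquad |z|,|w|\le1 .
$$
This curve is an annulus if $q\neq0$, and has a node if $q=0$. The boundary
loops of the neck are $a+b$ and $a'+b'$, where
\begin{equation}\label{neck}
b(z)=a'\Big(\zeta'+\frac q{z-\zeta}\Big)-a'(\zeta'),\qquad
b'(w)=a\Big(\zeta+\frac q{w-\zeta'}\Big)-a(\zeta).
\end{equation}
Their flows are opposite, since $\Omega$ vanishes on holomorphic curves.

\begin{lemma}\label{l:neck}
Let $a_0,a'_0\in\HH_+$ be discs that meet transversally at their centers. For
$(a,a')$ near $(a_0,a_0')$ and small $t$, there is a unique neck with small
$\zeta,\zeta',q$ such that $\varphi(a+b)=t$. It depends holomorphically on
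$(a,a',t)$. The map $(a,a')\mapsto(b,b')$ has size and Lipschitz constant
$O(|t|)$.
\end{lemma}

\begin{proof}
Transversality determines $\zeta$ and $\zeta'$. By (\ref{residue}), the
derivative of the flow in $q$ at the initial point is
$2\pi i\,\Omega(\dot a'_0(0),\dot a_0(0))\ne0$, so $t$ determines $q$. For
$t=0$ we get $q=0$ and $b=b'=0$. The Cauchy estimates give the last claim.
\end{proof}

\subsection{Pieces}
Let $Y$ be a projective $K3$ surface. A {\it piece} is a map $f:C\to Y$ from a
connected nodal curve of arithmetic genus $0$ that is birational onto its
image on each component, and maps the two branches at each node to different
germs of curves. It is equipped with finitely many smooth marked points, its
{\it sockets}. One socket is {\it distinguished}. There $f$ must be an
immersion, and we fix a vector $v$ transversal to $f$. The image curves may
have arbitrary singularities and tangencies.

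Around each socket, and around each node on both of its branches, fix a
M\"obius coordinate $z$. We take the discs $|z|\le2$ disjoint and mapped into
charts, with one chart for the two branches of a node. Removing the discs
$|z|<1$ from a component leaves its {\it core}.

Let $(Y_s,\Omega_s)$ be a deformation of $Y=Y_0$. A core has a Stein
neighborhood on which $f^*TY$ is trivial. By the tubular neighborhood theorem
\cite[Sect.~3.3]{forst}, there is a holomorphic map $\Psi(z,\xi,s)\in Y_s$,
biholomorphic in the small variable $\xi\in\CC^2$, with $\Psi(z,0,0)=f(z)$.
So the maps $u$ from the cores to $Y_s$ that are close to $f$ are given by
holomorphic functions $\xi(z)$, which we take with boundary values in $\HH$.

Given small {\it inputs} $b_j\in\HH_-$, one for each socket, we look for $u$,
a number $\lambda\in\CC$ and a triple $(\zeta,\zeta',q)$ at each node, such
that:
\begin{itemize}
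\item[(a)] at each node, the regular and principal parts of the two boundary
loops of $u$ satisfy $a(\zeta)=a'(\zeta')$ and (\ref{neck});
\item[(b)] at the $j$-th socket the principal part of $u$ is $b_j$, except at
the distinguished socket, where it is $b_j+\lambda v/z$;
\item[(c)] at three fixed points of each core, where $f$ is an immersion,
$\xi$ lies in a fixed line transversal to $f$.
\end{itemize}
The regular parts $a_j$ of $u$ at the sockets are the {\it outputs}. By the
Stokes theorem, the flows of $u$ at the sockets add up to $\Omega_s([f])$.
Hence, by (\ref{residue}), a small solution satisfies
\begin{equation}\label{balance}
\lambda=0\quad\Longleftrightarrow\quad
\sum\nolimits_j\varphi(a_j+b_j)=\Omega_s([f]).
\end{equation}

\begin{lemma}\label{l:piece}
\begin{itemize}
\item[i)] A closed holomorphic curve in $Y$ made of cores, necks and discs
sufficiently close to those of $f$ is a reparametrization of $f$.
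\item[ii)] The small solutions of {\rm(a)--(c)} are parametrized by the zeros
$y\in\CC^\mu$ of a holomorphic germ $\kappa(y,b,s)\in\CC^\mu$, and the outputs
are given by holomorphic germs $a_j(y,b,s)$. The zero $y=0$ of
$\kappa(\cdot,0,0)$ is isolated.
\item[iii)] If $C=\PP^1$ and $f$ is an immersion, then $\mu=0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The curve lies in the finite union $Z$ of the rational curves of bounded
degree. Suppose that $q\ne0$ at some node. The central part of the neck is
then a connected smooth curve mapped into a small ball, hence into a single
branch of $Z$. But its two ends are close to different branches. So all $q$
vanish, and each component is mapped birationally onto the same curve as
before. Different branches meet in isolated points, so the nodes do not move.

ii) On one core, the linearization of $\xi\mapsto(\text{principal parts})$ has
kernel $H^0(\PP^1,f^*TY)$ and cokernel $H^1(\PP^1,f^*TY)$. Its index is $2$,
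and becomes $-1$ after imposing (c). Each node adds three unknowns and two
equations, and the right-hand sides of (\ref{neck}) have derivatives of
finite rank at $q=0$. Since $C$ is a tree and $\lambda$ is one more unknown,
the system is Fredholm of index $0$. The Lyapunov--Schmidt reduction gives
$\kappa$. If $b=0$ and $s=0$, then $\lambda=0$ by (\ref{balance}). The
solution is then a closed curve, and it equals $f$ by i) and (c).

iii) The normal component of an element of the kernel is a section of
$\mathcal O(-2)$ with at most one simple pole, so it vanishes. Then the
variation of $\lambda$ vanishes, and the tangential component is a vector
field with three zeros.
\end{proof}

\subsection{Trees}
Let $p$ be a socket of a piece $f$ on $X$. A {\it sequence of caps} at $p$
consists of classes $\gamma_\nu\in\Lambda$ with periods
$\tau_\nu=\Omega(\gamma_\nu)\to0$, and of uniformly Lipschitz maps $o_\nu$
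from a fixed ball about $0$ in $\HH_-$ to $\HH_+$, with two properties:
\begin{itemize}
\item the discs $o_\nu(0)$ converge to a disc whose center is a transversal
intersection with $f$ at $p$;
\item if $\varphi(o_\nu(b)+b)=\tau_\nu$, then the loop $o_\nu(b)+b$ bounds, on
the side $|z|\ge1$, a compact connected nodal holomorphic curve of genus $0$.
Completed by a disc in the chart, this curve has class $\gamma_\nu$.
\end{itemize}

Fix finitely many pieces on $X$, and sequences of caps at some of their
sockets. A {\it tree} has as its vertices any finite number of copies of these
pieces, and the caps of index $\nu$, each used at most once. Each socket is
joined either to its cap or to one other socket. Two joined sockets must be
mapped to the same point, transversally, and use the same chart.

\begin{prop}\label{p:tree}
Let $\varepsilon>0$. The following holds for all large $\nu$, uniformly in
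the tree. If the periods of the caps add up to $0$, then the tree can be
glued into a closed nodal holomorphic curve of genus $0$ in $X$, which is
$\varepsilon$-close to each piece and in which all inputs are smaller than
$\varepsilon$. A node of a piece, or a junction of two vertices, is smoothed
if the periods of the caps on one side of it have a nonzero sum.
\end{prop}

\begin{proof}
There is a unique way to assign flows to the two ends of the edges so that
they are opposite on each edge, equal the period at each cap, and add up to
$0$ at each piece. They are bounded by the sum $\delta_\nu$ of the absolute
values of the periods, and $\delta_\nu\to0$.

Choose $r>0$ small. For each piece $i$, we require that $\kappa_i(y,0)\ne0$
for $0<|y|\le r$. We also require that the outputs stay in the range of Lemma
\ref{l:neck} when $|y|\le r$ and the inputs have norm at most $r$. Fix
$y=(y_i)$ with all $|y_i|\le r$. Given inputs at all vertices, take the
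outputs, and then the principal parts of the necks with these regular parts
and the assigned flows. In the supremum norm this map has size and Lipschitz
constant $O(\delta_\nu)$, independently of the tree. So it has a unique
fixed point $b(y)=O(\delta_\nu)$, continuous in $y$.

For large $\nu$, the maps $y\mapsto(\kappa_i(y_i,\vartheta b_i(y)))_i$ with
$0\le\vartheta\le1$ do not vanish on the boundary of the product of the balls.
For $\vartheta=0$ the degree is a product of multiplicities of isolated zeros
of holomorphic maps, so it is positive. Hence there is a zero for
$\vartheta=1$. By (\ref{balance}) all $\lambda$ vanish, and the caps receive
the flows that they require. So cores, necks and caps fit together. Finally,
a neck with nonzero flow has $q\ne0$.
\end{proof}

\subsection{Doubles}\label{ss:double}
Now let $X$ be real. For a loop or a disc $\ell$, put
$\bar\ell(z)=c(\ell(\bar z))$. Then
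$\varphi(\bar\ell)=-\overline{\varphi(\ell)}$. We use two ways to join a tree
to its conjugate.

The first is a {\it real cap}. It is defined like a cap, with given numbers
$\tau_\nu\to0$ that we still call periods. The difference is that the loop
$\ell=o_\nu(b)+b$ and its conjugate $\bar\ell$ together bound a real curve of
genus $0$, and lie on one irreducible component of it. The proof of
Proposition \ref{p:tree} is unchanged if one of the caps is real. Attaching
the conjugate of the rest of the tree along $\bar\ell$ gives a closed real
curve.

The second is a solitary node. Call a socket $p$, other than the
distinguished one, {\it solitary} if it is an isolated point of
$f^{-1}(\Sigma)$ at which the local intersection number of $f$ with $\Sigma$
is not zero.

\begin{prop}\label{p:double}
Consider trees in which one fixed solitary socket $p$ is left unjoined. There
is a sign such that the conclusion of Proposition \ref{p:tree} holds for the
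union of the tree and its conjugate, joined at $p$, whenever the sum of the
periods of the caps is a nonzero real number of that sign. The resulting curve
is real, and its neck at $p$ contains a circle of real points mapped to $\Sigma$.
\end{prop}

\begin{proof}
Use a real chart at $f(p)$, and a neck with $a'=\bar a$, $\zeta'=\bar\zeta$ and
$q\ge0$, where $a$ is the output at $p$. For small $q$, equation (\ref{neck})
determines the input $b_p$, by contraction, in terms of $y,\zeta,q$ and the
other inputs $b$ of this piece. Put
$$
F(y,\zeta,q;b)=\big(\kappa,\ \im a(\zeta),\ \re\varphi(a+b_p)\big)
\in\CC^\mu\times\RR^2\times\RR .
$$
If $\im a(\zeta)=0$, the neck exists. Its boundary loops are conjugate and have
opposite flows, so these flows are real.

If $F(y,\zeta,q;0)=0$, then $\lambda=0$ by (\ref{balance}). We get a closed curve
near the double of the piece. This double is again a piece, since the branch of
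$f$ at $p$ is not real. By Lemma \ref{l:piece} i), the origin is therefore the
only zero of $F(\cdot\,;0)$ in the box
$B=\{|y|\le r,\ |\zeta|\le r,\ 0\le q\le r\}$, for small $r$.

On the face $q=0$ we have $b_p=0$, and the last component of $F$ vanishes for
all $b$. For $b=0$, the degree of the first two components on this face is, up
to sign, the product of the multiplicity of $\kappa$ and the local
intersection number at $p$. So it is not zero. It equals, up to sign, the
difference between the degrees of $F$ on $B$ over $(0,0,t)$ and over
$(0,0,-t)$, for small $t>0$. Hence one of these two degrees is not zero. This
selects the sign.

Now repeat the proof of Proposition \ref{p:tree}, with $B$ in place of the ball
of this piece and with the equation $F=(0,0,t)$, where $t$ is the flow assigned
to $p$. During the homotopy no solution lies on the face $q=0$, because $t\ne0$,
and none lies on the rest of the boundary, because $\delta_\nu$ is small. We
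obtain a solution with $q>0$. The circle $|z-\zeta|^2=q$ of the neck consists
of real points.
\end{proof}

\subsection{Distinctness}\label{ss:blocks}
Let $E\ne E'$ be rational curves on $X$ with a transversal intersection point
$O$. A {\it block} is a piece whose components form a chain with images
$E',\Gamma_1,\dots,\Gamma_n,E$. We require that $n\geq1$, that the $\Gamma_i$
differ from $E$ and $E'$, and that any three consecutive images are distinct.
A block has two sockets, over $O$, one on $E'$ and one on $E$. So blocks can be
joined in any order.

Fix $M$ blocks with different sequences of images. Consider the trees formed by
a fixed initial part, which ends with a socket on $E$ over $O$, a word of $l$
blocks, and a fixed final part. Suppose that they have been glued with all nodes
along the word smoothed, including those at its two ends. To each word we
associate the image of the irreducible component that contains the blocks. It
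is a rational curve of degree $O(l)$.

\begin{lemma}\label{l:distinct}
If $\varepsilon$ is small enough, independently of $l$, then each rational curve
is associated with at most $O(l)$ words.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the images of all the pieces. Take small disjoint balls
around the singular points of $Z$. On each branch $\beta$ of $Z$ in such a ball,
mark an interior point $x_\beta$ other than the center. Each component of a
chain with image $\Gamma\supset\beta$ gives a {\it sheet} of the glued curve at
$x_\beta$, which is a graph over a fixed disc in $\Gamma$.

Let $u,u'$ be the glued maps for two words, with sequences of images
$(\Gamma_j)$ and $(\Gamma_j')$. Suppose that $\Gamma_{j-1}=\Gamma'_{j-1}$, that
$\Gamma_j=\Gamma_j'$, and that the $j$-th sheets coincide at some marked point.
We claim that the same holds for $j+1$.

Let $A$ be the annulus in the domain of $u'$ that corresponds to the $j$-th
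component together with the two adjacent branches $\beta^-\subset\Gamma_{j-1}$
and $\beta'\subset\Gamma'_{j+1}$. By the proper mapping theorem, $u'(A)$ is
analytic away from $u'(\partial A)$. Let $\beta\subset\Gamma_{j+1}$ be the branch
that follows the $j$-th component in the first chain. In the domain of $u$, join
the common sheet to the sheet at $x_\beta$ by a path along the $j$-th component
and through the next neck. The image of this path avoids $u'(\partial A)$, which
is close to $\partial\beta^-\cup\partial\beta'$. By analytic continuation, the
sheet of $u$ at $x_\beta$ lies in $u'(A)$, hence close to
$\beta^-\cup\Gamma_j\cup\beta'$. As $\Gamma_{j+1}$ differs from $\Gamma_{j-1}$ and
$\Gamma_j$, we get $\beta=\beta'$. Since $u'(A)$ has only one sheet at $x_\beta$,
the claim follows.

By induction, the sheet of the first copy of $E'$ at a fixed marked point
determines the word. Fix a non-rational irreducible curve $G$ that crosses $E'$
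transversally at this point. The sheet meets $G$, and it is determined by the
resulting local branch of the associated curve $C$. There are at most
$G\cdot C=O(l)$ branches of $C$ at points of $G$.
\end{proof}

\section{Construction of caps}\label{s:caps}

In this section $X$ is any projective $K3$ surface with $\rho\le19$. Let
$P\subset\Lambda_\RR$ be the oriented plane spanned by $\re\Omega$ and
$\im\Omega$. It contains at most one rational line. If there is one, we denote
by $e$ its primitive generator. Let $T=(\Pic X)^\perp$, let $\pi$ be the
orthogonal projection to $T_\RR$, and let $K=T_\RR\cap P^\perp$. The space $K$ is
negative definite, of dimension $20-\rho>0$. Note that $\Omega$ is injective on
$T_\QQ$.

\subsection{Models}
We need a $K3$ surface $X_0$ with smooth rational curves $A,A',B_1,B_2,B_3$ such
that $A\cdot B_i=A'\cdot B_i=1$, all other pairs being disjoint. If $e$ exists,
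we also need a marking $H^2(X_0,\ZZ)=\Lambda$ for which $e$ lies in the period
plane of $X_0$.

A general quartic through four lines of each ruling of a smooth quadric is
smooth, and contains five such curves. They span a lattice of signature $(1,4)$.
Let $S$ be its saturation. A very general deformation that preserves $S$ has
Picard lattice $S$ and retains the five curves. The classes of smooth rational
curves are the walls of a Weyl chamber, so every $K3$ surface with Picard lattice
$S$ contains such a configuration. By \cite[Cor.~1.13.5]{nik}, the lattice
$S^\perp$ contains a hyperbolic plane, hence a primitive vector $e'$ with
$e'^2=e^2$. We take for $X_0$ the surface whose period plane is spanned by $e'$
and a very general positive vector of $(S+\ZZ e')^\perp_\RR$. Primitive vectors
of $\Lambda$ with the same square are equivalent, so we may assume that $e'=e$.
If $e$ does not exist, any $X_0$ with five such curves will do.

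We call the following three chains {\it letters}:
\begin{gather*}
A\,B_2\,A'\,B_3\,A\,B_2\,A'\,B_1,\qquad
A\,B_3\,A'\,B_2\,A\,B_3\,A'\,B_1,\\
A\,B_2\,A'\,B_1\,A\,B_3\,A'\,B_1 .
\end{gather*}
In any word made of letters, consecutive curves meet transversally, and each curve
is entered and left at different points. The classes $W_1,W_2,W_3$ of the letters
are linearly independent and have square $4$.

Let $X_s$ be the Kuranishi family of $X_0$, with period planes $P_s$.

\begin{lemma}\label{l:model}
Let $k\in K$ with $k^2=-H^2$. There are arbitrarily small $s$ and isomorphisms
$X_s\cong X$ under which:
\begin{itemize}
\item[i)] the rays of $W_1,W_2,W_3$ are arbitrarily close to the ray of $H+k$; in
particular, $W_a\cdot C>0$ for every curve $C\subset X$;
\item[ii)] $\sum x_a\Omega(W_a)=0$ for some real numbers $x_1,x_2,x_3>0$.
\end{itemize}
If $e$ exists, then $e\in P_s$, and the isomorphism takes $e$ to $\pm e$.
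\end{lemma}

We call such an isomorphism a {\it model}.

\begin{proof}
We use two results. By Verbitsky \cite[Thm.~2.5]{v}, the closure of the orbit
$O(\Lambda)P$ contains all oriented positive planes if $e$ does not exist, and
all those through $e$ otherwise. By Ratner \cite{rat}, the forward orbit of a
point under a unipotent flow on a homogeneous space of finite volume is
equidistributed for a measure whose support contains that point. Hence, for a
unipotent one-parameter group $U_t\subset SO(\Lambda_\RR)$, there are
$t_\nu\to\infty$ and $\epsilon_\nu\to1$ with
$g_\nu=U_{t_\nu}\epsilon_\nu\in O(\Lambda)$. Unipotent orbits in the K\"ahler
cone are used in a similar way in \cite[Sect.~3]{v}.

If $e$ does not exist, choose a small $s$ such that $0$ is interior to the
triangle with vertices $\Omega_s(W_a)$. If $e$ exists, take $P_s$ through $e$,
with no other rational line. Then the $\Omega_s(W_a)$ lie on a real line through
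$0$, and we arrange that they occur on both sides of $0$. Either condition
implies ii).

By Verbitsky's theorem, after a small change of $s$ there is
$\psi\in O(\Lambda)$ with $\psi(P_s)=P$. If $e$ exists, then $\psi(e)=\pm e$.
Indeed, along an approximating sequence the integral vectors $\psi^{-1}(e)$ are
bounded and accumulate only in the chosen plane. So our condition on the periods
persists. Replacing $\psi$ by $-\psi$ if necessary, we match the positive cones.

Put $\alpha=H+k$, so that $\alpha^2=0$. Choose $w\in P^\perp$ with
$w\cdot\alpha=0$ and $w^2=-2$, and let
$$
U_t(x)=x+t(x\cdot\alpha)w-t(x\cdot w)\alpha+t^2(x\cdot\alpha)\alpha .
$$
This unipotent group fixes $P$ pointwise. So $g_\nu\psi$ maps $P_{s_\nu}$ to $P$
for some $s_\nu\to s$, and $\Omega(g_\nu\psi W_a)\to\Omega(\psi W_a)$. If $e$
exists, then $g_\nu^{-1}e\to e$, so $g_\nu e=e$ for large $\nu$. Thus ii) holds for
$g_\nu\psi$.

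If $x_\nu\to x$ and $x\cdot\alpha>0$, then the ray of $g_\nu x_\nu$ tends to that of
$\alpha$. This applies to $\psi W_a$, whose $(1,1)$-part is in the positive cone
because $s$ is small. It also applies to $\psi\omega_\nu$, where $\omega_\nu$ are
K\"ahler classes on $X_{s_\nu}$ that converge to one on $X_s$. A class close to
$\alpha$ has an ample projection to $\Pic X\otimes\RR$, so it is positive on all
curves. This gives i), and shows that $g_\nu\psi\omega_\nu$ is a K\"ahler class on
$X$. By the Torelli theorem, $g_\nu\psi$ is induced by an isomorphism.
\end{proof}

We shall use Dirichlet's theorem in the following form. If $x$ lies in a rational
subspace of $\RR^n$, then this subspace contains integral points $m_\nu$ with
$m_\nu-l_\nu x\to0$ for some $l_\nu\to\infty$.

For a model, let $G\subset\CC$ be the closure of the group generated by the
$\Omega(W_a)$. By ii) and Dirichlet's theorem, there are integers $m_a\to+\infty$
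with $\sum m_a\Omega(W_a)\to0$. These sums are not zero, since
$\pi(\sum m_aW_a)\ne0$ by i). Therefore $G$ contains a real line, and the
combinations of the $\Omega(W_a)$ with nonnegative integer coefficients are dense
in $G$.

\subsection{Chains}
Consider a finite or two-sided infinite word of letters, written as a sequence of
curves $\Gamma_j$. Each $\Gamma_j$ is a piece on $X_0$ with an entry socket and an
exit socket, and $\mu=0$. Prescribe a flow $t_j$ at each exit, and the opposite
flow at the next entry. At the free ends of a finite word, use the input $0$.

Only finitely many kinds of pieces occur. So the contraction argument of
Proposition \ref{p:tree} gives $\delta>0$ such that, for all small $s$, all words
and all flows with $\sup|t_j|<\delta$, there is a unique small solution on $X_s$.
It is holomorphic in $(t_j)\in\ell^\infty$. Each of its cores and necks depends
continuously on the word and the flows for the product topology, since each
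iteration of the contraction involves only neighbors. By (\ref{balance}), the
number $\lambda$ of the $j$-th piece vanishes if
\begin{equation}\label{steps}
t_j-t_{j-1}=\Omega_s(\Gamma_j).
\end{equation}

From now on we use only models with $s$ so small that the absolute values of the
periods of the five curves have a sum $\eta<\delta/100$. Under a model, $\Omega_s$
is a multiple of $\Omega$ by a factor bounded above and below, so we measure all
flows by $\Omega$.

A segment or line in $\RR^3$ with a nonnegative direction can be followed by a
lattice staircase, within distance $1$ in each coordinate. Reading the steps as
letters gives a {\it staircase word}. The partial sums of the periods of its curves
stay within $8\eta$ of the image of the segment under
$x\mapsto\sum x_a\Omega(W_a)$.

\begin{lemma}\label{l:chain}
Fix a model, curves $C_1,\dots,C_n\subset X$ and a finite set $F\subset X$. There
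is a two-sided infinite word with flows $0<|t_j|\le9\eta$ that satisfy
(\ref{steps}) and lie in $G$ between letters, whose solution is an immersion
$u:\CC^*\to X$ with the following properties. It avoids $F$, it is transversal to
each $C_i$, and each $u^{-1}(C_i)$ is infinite.
\end{lemma}

\begin{proof}
Consider all infinite words with flows $|t_j|\le8\eta$ that satisfy (\ref{steps})
and lie in $G$ between letters. They form a compact space, which is not empty, as
the staircase along the line $\RR(x_1,x_2,x_3)$ shows. By Birkhoff's theorem it
contains a point that is recurrent under the shift by one letter. Fix it, and let
$u_\sigma$ be the solution with flows $t_j+\sigma$, where $|\sigma|<\eta$. These
data are still recurrent.

Exclude the countably many $\sigma$ for which some flow vanishes. Then the domain
of $u_\sigma$ is an annulus. Towards each end it contains infinitely many disjoint
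essential collars $1<|z|<2$, so it is isomorphic to $\CC^*$, with a coordinate
$Z$. The pull-back of $\Omega$ to the family of domains is $d\sigma\wedge\chi$,
where $\chi$ restricts to a holomorphic $1$-form on this $\CC^*$. Its period is
the derivative of the flow in $\sigma$, which is $1$.

On the circles $|z|=3/2$ of the collars, $\chi/dz$ is uniformly bounded, by the
Cauchy estimates. On the same circles $|d\log Z/dz|$ is uniformly bounded below,
by the Koebe distortion theorem applied to $\log Z$ as a univalent function of
$\log z$. By the maximum principle and Liouville's theorem, $\chi$ is a constant
multiple of $dZ/Z$. So $\chi$ has no zero, and the family is mapped to $X$ by a
local biholomorphism along this fiber.

In a small open set where the family is mapped biholomorphically, $\sigma$ becomes
a holomorphic function on $X$. It has countably many critical values on the smooth
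part of $C_i$, and takes finitely many values on $F$ and on the singular points of
the $C_i$. So, for $\sigma$ outside a countable set, $u_\sigma$ is an immersion
that avoids these points and is transversal to all $C_i$. Since $G$ contains a
line, we can take such a $\sigma$ in $G$.

Suppose that $u^{-1}(C_i)$ is finite. Take a boundary loop between two letters,
beyond all its points. By recurrence, a later such loop is arbitrarily close to it.
The part of the curve between them, closed by a thin annulus, is a cycle disjoint
from $C_i$. Its class is a nonempty sum of classes $W_a$, which contradicts
$W_a\cdot C_i>0$.
\end{proof}

\subsection{Holes}
A cap is a long finite chain that approximates $u$, with one hole in it.

\begin{lemma}\label{l:cap}
Let $u$ be as in Lemma \ref{l:chain}, and let it meet a piece on $X$ transversally
at a socket $p$, at the point $z_0$ of its domain. Let
$\gamma_\nu=\sum m_{a\nu}W_a$, where $m_{a\nu}\to+\infty$ and
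$\tau_\nu=\Omega(\gamma_\nu)\to0$. Then there is a sequence of caps at $p$ with the
classes $\gamma_\nu$, for large $\nu$. As $\nu\to\infty$ and the input tends to
$0$, they converge to $u$ on compact sets outside a small disc $\Delta$ around $z_0$.
\end{lemma}

\begin{proof}
{\it The words.} Number the curves so that $z_0$ is interior to the union $\Pi$ of
the core of $\Gamma_0$ and its two necks. Choose the distinguished socket of
$\Gamma_0$ so that $z_0$ is not on its circle. This does not change $u$, since
$\lambda=0$.

Take a long segment of the infinite word around $\Gamma_0$, made of whole letters.
Its entering flow lies in $G$, so it is approximated as well as we like by the
period of a staircase word. Put this word in front of the segment. For large $\nu$,
fewer than $m_{a\nu}$ letters of each kind have been used, and we append the
remaining ones as a staircase word. Prescribe the flows
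$$
t_j=\sum_{i\le j}\Omega(\Gamma_i)\quad(j<0),\qquad
t_j=-\sum_{i>j}\Omega(\Gamma_i)\quad(j\ge0).
$$
They are smaller than $20\eta$, and (\ref{steps}) holds for $j\neq0$. Let the length
of the segment and the accuracy increase slowly with $\nu$. Then the solutions
$u_\nu$ converge to $u$ on compact sets.

{\it The hole.} By means of the coordinate $z$ on its necks, regard $\Pi$ as an
annulus in $\Gamma_0=\PP^1$. Write the maps close to $u$ over a neighborhood of
$\Pi$ as $\Psi(z,\xi(z))$, with a tubular map $\Psi$ along $u$. Let $\Delta$ be a
small round disc about $z_0$, off the distinguished circle, and identify it with the
unit disc. An element $\beta\in\HH_-$ is then holomorphic on $\PP^1\setminus\Delta$.
We {\it push} a map on $\Pi\setminus\Delta$ by replacing $\xi$ with $\xi+\beta$.

We require that the core of $\Gamma_0$ match its two necks before the push, and
that these necks match $\Gamma_{\pm1}$ after the push, with the prescribed flows. For
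$\beta=0$ this is the old system. By the inverse function theorem, for small $\beta$
each of the two necks can be parametrized by its inner regular part together with
the regular part and the flow of its pushed outer loop. So the system changes only
in two of the maps of Lemma \ref{l:neck}, by holomorphic terms that vanish at
$\beta=0$. It remains a contraction on a ball of fixed radius around $u_\nu$. Its
solution is holomorphic in $\beta$ on a fixed ball, with bounds independent of $\nu$.

Let $\ell_\nu(\beta)$ be the pushed loop on $\partial\Delta$, read in the chart of
$p$. Before the push, the solution is holomorphic on $\Delta$. Hence the principal
part $b$ of $\ell_\nu(\beta)$ vanishes at $\beta=0$, and its derivative there sends
$\beta$ to the principal part of $J_\nu\beta$, where $J_\nu=\partial\Psi/\partial\xi$
along $u_\nu$. The matrices $J_\nu$ are holomorphic and uniformly invertible near
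$\overline\Delta$, and the same formula with $J_\nu^{-1}$ gives the inverse operator.
So $\beta$ is a holomorphic function of $b$ on a fixed ball. Let $o_\nu(b)$ be the
regular part of $\ell_\nu(\beta)$. These maps are uniformly Lipschitz on a smaller
ball, and $o_\nu(0)\to u|_\Delta$.

All pieces other than $\Gamma_0$ have $\lambda=0$. If
$\varphi(\ell_\nu)=\tau_\nu$, then $t_0-t_{-1}+\varphi(\ell_\nu)=\Omega(\Gamma_0)$.
By the Stokes theorem, the two pushed loops along the distinguished circle of
$\Gamma_0$ then have equal flows. As in (\ref{balance}), this forces the last
$\lambda$ to vanish.
\end{proof}

\subsection{Periods}
Each model gives a vector $\pi(\sum x_aW_a)\in K$, whose direction is close to that
of $k$. So we can fix $n\ge2$ models, the first of them arbitrary, such that every
vector of $K$ is a combination of their vectors $k_1,\dots,k_n$ with strictly
positive coefficients.

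\begin{lemma}\label{l:periods}
There are classes $\gamma_{i\nu}$, $1\le i\le n$, which satisfy the hypothesis of
Lemma \ref{l:cap} in the $i$-th model, have nonzero periods $\tau_{i\nu}$, and are
such that
\begin{itemize}
\item[i)] $\sum_i\tau_{i\nu}=0$.
\end{itemize}
If $X$ is real and $\re\Omega$ is not proportional to a rational class, we can
achieve instead that
\begin{itemize}
\item[ii)] $\sum_i\tau_{i\nu}$ is a nonzero real number of a prescribed sign.
\end{itemize}
\end{lemma}

\begin{proof}
For i), put $V=0$ and $k=0$. For ii), let $V$ be the $c$-invariant part of $T_\QQ$.
Since $V_\RR$ contains the irrational line spanned by $\re\Omega$, it has dimension
at least $2$, and we choose $0\ne k\in K\cap V_\RR$.

Write $k=\sum\mu_ik_i$ with $\mu_i>0$. The point $x=(\mu_ix_{ia})\in\RR^{3n}$ lies
in the rational subspace defined by $\pi(\sum m_{ia}W_{ia})\in V_\RR$. Dirichlet's
theorem gives integral points $m_\nu$ of this subspace with $m_\nu-l_\nu x\to0$. Put
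$\gamma_{i\nu}=\sum_am_{ia\nu}W_{ia}$. Then $m_{ia\nu}\to+\infty$ and
$0\ne\tau_{i\nu}\to0$. This proves i).

In case ii), $\pi(\sum_i\gamma_{i\nu})$ is a nonzero vector of $V$, so its period is
real and not zero. Pass to a subsequence along which the absolute value of this
period decreases strictly and $l_{\nu+1}>2l_\nu$. Then $m_{\nu+1}+m_\nu$ and
$m_{\nu+1}-m_\nu$ have the same properties, and their total periods have opposite
signs.
\end{proof}

By Lemmas \ref{l:chain} and \ref{l:cap}, caps with these classes can be attached to
any given rational curves, at distinct smooth points outside any given finite set.

\section{Abundance}\label{s:proof}

The hypotheses of Theorems \ref{main} and \ref{generic} imply $\rho\le19$. Indeed,
for $\rho=20$ the plane $P$ is rational, and so is its $c$-invariant line.

\subsection{Connectors}

\begin{prop}\label{p:hub}
Given distinct irreducible curves $C_1,\dots,C_m\subset X$ and a finite set $F$,
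there is a rational curve that crosses each $C_i$ transversally at some point outside
$F$ that is smooth on $\bigcup C_i$. In particular, $N(d)\to\infty$.
\end{prop}

\begin{proof}
Let $C_0$ be a rational curve \cite{mm}. Attach to it the $n$ caps of Lemma
\ref{l:periods} i). Choose the infinite chain $u$ of the first cap so that it crosses
each $C_i$ as required, at a point of its domain outside the hole. Glue this tree by
Proposition \ref{p:tree}. For large $\nu$, one irreducible component of the result
approximates $u$ on a connected compact set that contains all these points. Its image
is the required curve.
\end{proof}

\subsection{Complex growth}\label{ss:complex}
We first show that $N(d)$ grows at most exponentially. Embed $X$ in some $\PP^r$ by a
multiple of $H$, with equations of degree at most $a$. The $(r+1)$-tuples of binary
forms of degree $d$ that satisfy these equations form an affine variety. By the
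B\'ezout theorem it has at most $a^{(r+1)(d+1)}$ irreducible components. Since
rational curves do not move, the birational parametrizations of each rational curve of
degree $d$ in $\PP^r$ form an open subset of it, and these subsets are disjoint.

Take more than $\rho$ rational curves. Their classes are linearly dependent, so there
is a nonconstant rational function $\phi$ whose divisor is supported on their union
$D$. By Proposition \ref{p:hub}, choose a rational curve $E$ that crosses all
components of $D$. Then choose $E'$ that crosses these components, and crosses $E$ at
a point $O\notin D$. We may require that $E$ and $E'$ also cross finitely many further
curves given in advance, and that $O$ lie on none of them.

A curve on which $\phi$ is constant has bounded degree. So all but finitely many
rational curves $C$ differ from $E$, $E'$ and the components of $D$, and have a zero
and a pole of $\phi$ on their normalization. These two points lie over different
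components $D_0$ and $D_\infty$ of $D$. They give a block
$$
E',\ D_0,\ C,\ D_\infty,\ E .
$$
If the two nodes on $D_0$ have the same image in $X$, we omit $D_0$ and attach $C$
directly to $E'$. We treat $D_\infty$ in the same way.

Thus there is a constant $d_0$ such that, for each large $d$, we have
$M\ge N(d)-d_0$ blocks of degree at most $d+d_0$. Fix $d$. Take the caps of Lemma
\ref{l:periods} i). As the initial part of the tree use $E$ with the first cap, and as
the final part use $E'$ with the other caps. By Proposition \ref{p:tree}, one index
$\nu$ serves for all words of all lengths $l$. Since $\tau_{1\nu}\ne0$, all nodes
along the word are smoothed. Lemma \ref{l:distinct} gives
\begin{equation}\label{super}
N\big(l(d+d_0)+O(1)\big)\ \ge\ M^l/O(l),
\end{equation}
where the implied constants depend on $d$ but not on $l$. Hence
$$
\liminf_{x\to\infty}\frac{\log N(x)}x\ \ge\ \frac{\log(N(d)-d_0)}{d+d_0}
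$$
for every large $d$. The right-hand side is positive, and its upper limit equals that
of $\frac1d\log N(d)$. So $h$ exists, and $0<h<\infty$.

\subsection{Real growth}\label{ss:real}
To prove Theorem \ref{main}, we keep the blocks and change the ends of the tree, so
that it is glued to its conjugate as in Section \ref{ss:double}. Suppose that all
nodes between the word and its conjugate, and those along the word, are smoothed, and
that the resulting component has real points mapped to $\Sigma$. Its image is then a
real rational curve counted by $R_\Sigma$. Lemma \ref{l:distinct} gives
\begin{equation}\label{realsuper}
R_\Sigma\big(2l(d+d_0)+O(1)\big)\ \ge\ M^l/O(l),
\end{equation}
and the theorem follows by letting first $l$ and then $d$ tend to infinity.

If every rational curve has infinitely many points in $\Sigma$, then all of them are
real and $R_\Sigma=N$. So we may assume that some rational curve $C_0$ meets $\Sigma$
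in a finite set.

\smallskip
{\it Case 1: $\re\Omega$ is not proportional to a rational class.} We first find a
solitary socket. The class $\pi[\Sigma]$ is rational and $c$-invariant, and it is not
zero because $\Sigma$ has nonzero area. So it does not lie in $P$, and there is
$k\in K$ with $k^2=-H^2$ and $k\cdot[\Sigma]>0$. As $H\cdot[\Sigma]=0$, we can choose
the first model so that $W_a\cdot[\Sigma]>0$ for all $a$.

Glue the $n$ caps to $C_0$ as in Proposition \ref{p:hub}, with the chart of the first
socket disjoint from $\Sigma$. The first cap is then a part of a closed curve with
rational components, and it has a positive intersection number with $\Sigma$. Each
component is mapped through the normalization $f:\PP^1\to X$ of a rational curve. The
set $f^{-1}(\Sigma)$ consists of finitely many points and possibly, if the curve is
real, the circle $\PP^1(\RR)$. This circle contributes $0$ to the intersection number,
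because $c$ preserves the orientations of $X$ and $\Sigma$ and reverses that of the
curve. So, for some rational curve $E_1$, an isolated point has a nonzero
contribution. This is a solitary socket.

Choose $E$ so that it crosses $E_1$ at another point. As the initial part take the
piece $E_1\cup E$, with the solitary socket and the socket over $O$. As the final part
take $E'$ with all $n$ caps of Lemma \ref{l:periods} ii), with the sign required by
Proposition \ref{p:double}. The total period is not zero, so all nodes between the
solitary socket and the final part are smoothed. This gives (\ref{realsuper}).

\smallskip
{\it Case 2: $\rho=1$ and $\re\Omega$ is proportional to $e$.} A $c$-invariant class
orthogonal to $e$ is algebraic, hence zero. So $c^*$ is $1$ on $e$ and $-1$ on
$e^\perp$. The components of $X_\RR$ have nonzero, invariant, pairwise orthogonal
classes, so $X_\RR=\Sigma$.

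The same involution of $\Lambda$ conjugates the period of $X_0$ and acts as $-1$ on
$H^{1,1}(X_0)$. By the Torelli theorem it defines a real structure on $X_0$. This
extends to the Kuranishi family, and the $X_s$ with $e\in P_s$ are real fibers. Every
model is a real isomorphism, because it is equivariant on cohomology. The five curves
are real, being unique in their classes. So are their intersection points, and their
periods on $X_s$ are purely imaginary.

Choose all charts, coordinates and other auxiliary data of Section \ref{s:caps} to be
real. For the tubular maps, this is done by averaging the inverse of a map with real
differential and its conjugate. All flows in Lemmas \ref{l:chain} and \ref{l:cap} are
now purely imaginary, so the equations are invariant under $\ell\mapsto\bar\ell$. By
uniqueness, the chains $u$ and $u_\nu$ are real.

In the first model, let $u$ cross $C_0$ at a non-real point $u(z_0)$. Repeat the proof
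of Lemma \ref{l:cap} for the classes $2\gamma_{1\nu}$, where $\gamma_{1\nu}$ is from
Lemma \ref{l:periods} i). This time make two holes, at $z_0$ and $\bar z_0$, and push
by the sum of $\beta$ and its conjugate. The solution is real, and it is real analytic
in $\beta$ with uniform bounds. The second summand is holomorphic on $\Delta$, so the
derivative of $b$ in $\beta$ is as before. If the first hole has the imaginary flow
$\tau_{1\nu}$, then so has the second. The two flows add up to
$\Omega(2\gamma_{1\nu})$, so $\lambda=0$. We have obtained real caps with periods
$\tau_{1\nu}$, and the component that carries their boundary has real points.

Choose $E$ so that it crosses $C_0$. As the initial part take $C_0\cup E$ with this
real cap, attached away from the node. As the final part take $E'$ with the other
$n-1$ caps. Proposition \ref{p:tree} gives (\ref{realsuper}). This completes the proof
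of Theorem \ref{main}. \qed

\subsection{Generic surfaces}
We now prove Theorem \ref{generic}. Part i) is the parity argument of
\cite[Sect.~2.4]{kr2}. If $X_\RR=\emptyset$, the singular points of a real rational
curve come in conjugate pairs, so its arithmetic genus is even. For odd $g$, the genus
$m^2(g-1)+1$ is odd.

If $X_\RR\ne\emptyset$, the first inequality in ii) follows from Theorem \ref{main}.
Let $X_\RR=\emptyset$ and let $g$ be even. By \cite{kr1}, the signed count $w_g$ is the
coefficient of $q^g$ in $\prod(1-q^{2s})^{-12}$, which is positive. So $|L|$ contains a
real nodal rational curve, with normalization $f$. Let $E$ cross it at $f(p)$.

Give $f$ the two sockets $p$ and $\bar p$, with conjugate coordinates and charts. Look
for equivariant maps of the core with principal part $b+\lambda v/z$ at $p$, where
$\lambda\in\RR$ and $\Omega(v,\dot f(0))=1$. The linearized problem is surjective.
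Indeed, its obstruction space without $\lambda$ is $H^1(f^*TX)=\CC$, which is detected
by the sum of the residues of $\Omega(\xi,df)$, and $\lambda$ contributes $2\lambda$ to
this sum. So we can choose a solution that is real analytic in $b$, with output $o(b)$.
By the Stokes theorem its flow at $p$ is real. By (\ref{residue}), it follows that
$\lambda=0$ whenever $\varphi(o(b)+b)$ is real.

Thus $o$ is a real cap on $E$ for every small real period. Use it in the initial part,
and use $E'$ with the caps of Lemma \ref{l:periods} ii) as the final part. That lemma
applies, since the invariant part of $\Lambda$ has rank $10$ and $\rho=1$. We get
(\ref{realsuper}) with $R$ in place of $R_\Sigma$.

It remains to bound $h$. The system $|L|$ contains exactly $c_g$ rational curves
\cite{yz,beau}. Let $E$ and $E'$ cross all of them at smooth points of their union, and
consider blocks $E',C_1,\dots,C_n,E$ with $C_i\in|L|$ and $n\ge2$. Suppose that
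$C_1,\dots,C_i$ and their nodes have been chosen. The curve $C_{i+1}$ must differ from
$C_i$ and $C_{i-1}$, and must meet the normalization of $C_i$ away from the previous
node.

The curves of $|L|$ that meet this normalization only at the previous node all cut the
same divisor on it. So they lie in one pencil through $C_i$. Its only base point has a
single preimage, so it is a smooth point of $C_i$, and the general member of the pencil
is smooth. The number of singular members is then at most the degree $6g+18$ of the
discriminant of $|L|$. Hence there are at least $(c_g-6g-20)^n$ blocks of degree
$n+O(1)$. The argument that gave (\ref{super}), followed by $n\to\infty$, yields
$h\ge\log(c_g-6g-20)$. \qed

\section{Concluding remarks}

\subsection{On vanishing invariants}
The proof of Theorem 2.6 in \cite{kr2} gives surfaces of every odd genus $g\ge3$ whose
real locus is a torus or two tori, and which have no real rational curve in $|L|$. By
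Theorem \ref{generic}, the same surfaces contain at least $(c_g-6g-20)^{m/2-o(m)}$ real
rational curves in the systems $|L|,\dots,|mL|$. As $g$ grows, the exponent per unit of
degree is asymptotic to $2\pi\sqrt g$, which is the rate found in \cite{kr2} for real
loci of positive Euler characteristic. Our argument is not effective, and it does not
bound the degree of the first real curve.

\subsection{On the exponent}
We prove only a lower bound. We do not know whether $\frac1d\log R_\Sigma(d)$ converges,
or for which surfaces its limit is $h/2$. The asymptotics in \cite{kr2} suggest a larger
value when $X_\RR$ has negative Euler characteristic.

\subsection{On the hypotheses}
Among the surfaces with real points, Theorem \ref{main} leaves out those with $\rho\ge2$
for which $\re\Omega$ is proportional to a rational class. They have no small nonzero
real periods, which Proposition \ref{p:double} needs. For $\rho=20$ there are no small
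nonzero periods at all, and a different construction is required.

\end{document}
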